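\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}
\title{Nonvanishing permanents by approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that three invertible $n\times n$ matrices over any field, placed side by side, contain an $n\times n$ submatrix with nonzero permanent. This is Kahn's permanent conjecture with three matrices in place of two. If every row is repeated $m$ times, where $m!\neq0$, then $2m+1$ matrices suffice, and in odd characteristic $p$ so do $m+(p+1)/2$. We obtain the permanent conjecture of Alon, Linial and Meshulam with $(3p-1)/2$ matrices in place of $p$, and DeVos's choosability conjecture up to a factor of two. The proofs use approximation systems to control the local cohomology of complexes of differential operators.
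\end{abstract}
\maketitle

\section{Introduction}\label{sec:1}

Let $k$ be a field. A matrix over $k$ has \emph{full permanent rank} if one of its square submatrices meets every row and has nonzero permanent. We write $M^{(m)}$ for the matrix in which each row of $M$ is repeated $m\geq1$ times. Every maximal permanent of $M^{(m)}$ is a multiple of $m!$, so we always assume that $m!\neq0$ in $k$.

We study the following question. Is there a number $c$, independent of $n$, such that
\[
(A_1\,|\cdots|\,A_c)^{(m)}
\]
has full permanent rank for all invertible $n\times n$ matrices $A_1,\dots,A_c$? We show that there is, and that it can be chosen independently of the field as well. One may take $c=2m+1$ (Theorem~\ref{thm: any field}). In odd characteristic $p$ one may also take $c=m+(p+1)/2$ (Theorem~\ref{thm: char p}). In particular, three matrices suffice for $m=1$ over every field.

The question comes from two conjectures of the 1990s. Kahn conjectured that two copies of one matrix suffice for $m=1$ (see \cite{yu1}). Alon, Linial and Meshulam \cite{alm} conjectured that $p$ matrices suffice for $m=p-1$ in characteristic $p$, and they obtained bounds that grow like $\log n$. The closest earlier result is that of Yu \cite{yu3}, who recently showed that four matrices suffice for $m=2$ in characteristic $3$. We know of no published bound independent of $n$ in any characteristic $p\geq5$. Our theorems settle the question of boundedness, but they do not reach the conjectured constants $2$ and $p$.

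As an application, we show that for an invertible matrix $A$ and arbitrary sets $X_1,\dots,X_n$ of four field elements there is an $x\in X_1\times\dots\times X_n$ such that $Ax$ has no zero coordinate. This list statement contains the Alon-Jaeger-Tarsi conjecture as a special case.

Our method grows out of the approximation systems of Derksen and Sidman \cite{ds}, which in turn extend an argument of Conca and Herzog \cite{ch}. A permanent is a coefficient of a product of linear forms, and approximation bounds the regularity of the ideal generated by all such products of a given length. We assemble these ideals into complexes whose maps are differential operators. The regularity bound lets us check exactness at points other than the origin, where the problem has fewer variables. The idea of studying an arrangement by comparing de Rham complexes goes back at least to Esnault, Schechtman and Viehweg \cite{esv}, and Bath \cite{bath} has combined such comparisons with regularity bounds in characteristic zero.

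In \S\ref{sec:2} we pass from permanents to ideals and bound the regularity of these ideals. In \S\ref{sec:3} we prove a criterion for exactness. We apply it to a logarithmic de Rham complex in \S\ref{sec:4} and to an infinite free resolution in \S\ref{sec:5}.

\section{Products of linear forms}\label{sec:2}

Let $V=k^n$, let $S=k[x_1,\dots,x_n]$ be its coordinate ring, and let $\m=(x_1,\dots,x_n)$. This section introduces the ideals that we will use and records their basic properties.

\begin{defin}
Let $\A=(f_1,\dots,f_d)$ be a list of nonzero linear forms in $S$, with repetitions allowed. For $T\subseteq\{1,\dots,d\}$ put $f_T=\prod_{v\in T}f_v$. For $b\geq1$ let
\[
I_b(\A)=(f_T : |T|=b),
\]
and let $I_b(\A)=S$ for $b\leq0$. For a subspace $X\subseteq V$, let $\A_X$ be the sublist of forms that vanish on $X$, and let $w(X)$ be the number of remaining members of $\A$.
\end{defin}

If $\A$ consists of $c$ bases of $S_1$, then $w(X)\geq c\dim X$. The ideals $I_b(\A)$ decrease with $b$, and the Leibniz rule gives
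\begin{equation}\label{eq: leibniz}
\frac{\partial}{\partial x_i}\,I_{b+1}(\A)\subseteq I_b(\A).
\end{equation}
Suppose that $z\in X$ and that every member of $\A$ vanishing at $z$ belongs to $\A_X$. The other $w(X)$ members are units in the local ring $S_z$, so
\begin{equation}\label{eq: local}
I_b(\A)S_z=I_{b-w(X)}(\A_X)S_z\qquad\text{for all }b.
\end{equation}

An $n\times d$ matrix $M$ without zero columns determines a list of \emph{column forms} $f_v=\sum_iM_{iv}x_i$. The next lemma translates our problem into a statement about their products.

\begin{lem}\label{lem: perm}
Suppose that a monomial $x^\beta$ appears in some product $f_T$ of column forms of $M$, where $\beta_i\geq m$ and $\beta_i!\neq0$ in $k$ for all $i$. Then $M^{(m)}$ has full permanent rank.
\end{lem}

\begin{proof}
If $\beta_i>m$, then $x^\beta/x_i$ appears in
\[
\frac{\partial f_T}{\partial x_i}=\sum_{v\in T}M_{iv}f_{T\setminus\{v\}},
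\]
and hence in some $f_{T\setminus\{v\}}$. Repeating this step, we may assume that $\beta_i=m$ for all $i$. The columns of $M^{(m)}$ indexed by $T$ then form a square matrix. Its permanent is $(m!)^n$ times the coefficient of $x^\beta$ in $f_T$.
\end{proof}

For the rest of this section $k$ is infinite. We use the description of Castelnuovo-Mumford regularity by local cohomology \cite[Chapter 4]{eisenbud}: a finitely generated graded module $E$ has $\reg E\leq\rho$ if and only if $H^i_\m(E)_j=0$ whenever $i+j>\rho$. We need approximation systems of degree one only.

\begin{thm}[Corollary 3.6 in \cite{ds}]\label{thm: ds}
Let $E$ be a finitely generated graded $S$-module, generated in degrees at most $\rho$. Let $E\to E_v$, for $1\leq v\leq d$, be graded surjections whose kernels are annihilated by homogeneous ideals $J_v$ with $\sum_vJ_v=\m$. If $\reg E_v\leq\rho-1$ for all $v$, then $\reg E\leq\rho$.
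\end{thm}

The following bound is a theorem of Burity, Toh\u{a}neanu and Xie \cite{btx}. We include the short proof by approximation.

\begin{prop}\label{prop: reg}
For $b\geq1$ we have $\reg S/I_b(\A)\leq b-1$. Consequently, for every integer $b$,
\[
H^i_\m(S/I_b(\A))_j=0\qquad\text{for all $i$ and all $j\geq b$}.
\]
\end{prop}

\begin{proof}
We use induction on $b$. The bound is clear if $b=1$ or if $\A$ is empty. Adjoining variables does not change regularity, so we may replace $S$ by the subring generated by $\A$ and assume that the $f_v$ generate $\m$. Let $\A-f_v$ be the list with its $v$-th member removed. Then
\[
f_v\cdot I_{b-1}(\A-f_v)\subseteq I_b(\A)\subseteq I_{b-1}(\A-f_v).
\]
Thus $S/I_b(\A)$ maps onto $S/I_{b-1}(\A-f_v)$ with kernel annihilated by $f_v$. Each target has regularity at most $b-2$, and Theorem~\ref{thm: ds} applies with $\rho=b-1$. The last assertion follows, since the module is zero for $b\leq0$.
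\end{proof}

\section{A criterion for exactness}\label{sec:3}

In this section $k$ is algebraically closed of characteristic $p>0$. Put
\[
R=k[x_1^p,\dots,x_n^p],
\]
with the grading inherited from $S$. Partial derivatives are $R$-linear, and $S$ is a finite $R$-module. We can therefore treat complexes of differential operators as complexes of finitely generated $R$-modules.

The maximal ideals of $R$ correspond bijectively to the points $z\in V$, and a subscript $z$ denotes localization at such an ideal. We write $H^i_\m$ for local cohomology with support in $\m\cap R$. For $S$-modules both notations have their usual meaning, because $g^p\in R$ for all $g\in S$. Differentials will lower the homological index by one and preserve the grading.

We begin with a diagram chase of the kind used by Gruson, Lazarsfeld and Peskine \cite{glp}.

\begin{lem}\label{lem: chase}
Let $C$ be a complex of finitely generated graded $R$-modules, and fix integers $q$ and $j$. Suppose that $H^i_\m(C_l)_j=0$ for all $i$ and $l$, and that $\dim H_{q+i}(C)\leq i$ for all $i\geq0$. Then $H_q(C)_j=0$.
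\end{lem}

\begin{proof}
Let $B_l\subseteq Z_l\subseteq C_l$ be the boundaries and the cycles, and let $i\geq0$. The sequence $0\to Z_{q+i+1}\to C_{q+i+1}\to B_{q+i}\to0$ gives
\[
H^{i+1}_\m(B_{q+i})_j\cong H^{i+2}_\m(Z_{q+i+1})_j.
\]
The module $H_{q+i+1}(C)$ has dimension at most $i+1$, so its $(i+2)$-nd local cohomology is zero. The right-hand side is therefore a quotient of $H^{i+2}_\m(B_{q+i+1})_j$. These groups vanish for $i\geq n$, and descending induction on $i$ yields $H^1_\m(B_q)_j=0$.

We also have $H^0_\m(Z_q)_j\subseteq H^0_\m(C_q)_j=0$, and so $H^0_\m(H_q(C))_j=0$. This proves the lemma, since $H_q(C)$ is graded of finite length.
\end{proof}

For a finite list $\B$ of linear forms and a point $z\in V$, let $X(\B,z)$ be the subspace cut out by those members of $\B$ that vanish at $z$. It contains $z$, and only finitely many subspaces arise in this way.

\begin{thm}\label{thm: criterion}
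Let $N\subseteq K$ be complexes of graded $R$-modules, and let $e$ and $s$ be integers. Suppose that for each $q$ there are finite decompositions
\[
K_q=\bigoplus_\tau S\tau,\qquad
N_q=\bigoplus_\tau I_{e-\deg\tau}(\A_\tau)\,\tau,
\]
where $S\tau$ is a copy of $S$ with generator in degree $\deg\tau$, and each $\A_\tau$ is a list of linear forms. Assume that:
\begin{itemize}
\item[(a)] $H_q(K)_j=0$ for all $q\leq s$ and $j<e$;
\item[(b)] there is a finite list $\B$ of linear forms such that $H_q(K/N)_z=0$ whenever $z\neq0$ and $q\leq s+\dim X(\B,z)-1$.
\end{itemize}
Then $H_q(K/N)=0$ for all $q\leq s$.
\end{thm}

\begin{proof}
Put $C=K/N$ and let $q\leq s$. The complex $N$ is zero in degrees less than $e$, so (a) gives $H_q(C)_j=0$ for $j<e$.

Now let $j\geq e$. Proposition~\ref{prop: reg} gives $H^i_\m(C_l)_j=0$ for all $i$ and $l$. By (b), a nonzero point $z$ in the support of $H_{q+i}(C)$ satisfies
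\[
\dim X(\B,z)\leq q+i-s\leq i.
\]
For $i\geq0$ this support thus lies in a finite union of subspaces of dimension at most $i$. Lemma~\ref{lem: chase} gives $H_q(C)_j=0$.
\end{proof}

In the applications only $H_0$ is of interest. The parameter $s$ is there so that (b) can be verified by induction on the number of variables.

\section{Permanents over an arbitrary field}\label{sec:4}

An invertible matrix may have permanent zero.

\begin{example}
Suppose that the characteristic is not $2$, and let $A$ be a block diagonal matrix with all blocks equal to
\[
\begin{pmatrix}1&1\\1&-1\end{pmatrix}.
\]
Then $A$ is invertible, but a submatrix with nonzero permanent meets at most half of its rows. Yu \cite{yu1} proved that half can always be attained.
\end{example}

A second copy of the matrix is expected to remove the obstruction.

\begin{conj}[Kahn, see \cite{yu1}]\label{conj: kahn}
If $A$ is invertible, then $(A\,|\,A)$ has full permanent rank.
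\end{conj}

We will prove the corresponding statement for three matrices, which need not be equal. The coefficient in Lemma~\ref{lem: perm} is the residue of a differential form, and residues vanish on exact forms. This suggests the following construction.

Let $k$ be algebraically closed of characteristic $p$, and fix an integer $a$ with $1\leq a<p$. Choose $0\leq r\leq n$ and put
\[
h=x_1\cdots x_r,\qquad
\omega_i=\begin{cases}dx_i/x_i&\text{if }i\leq r,\\ dx_i&\text{if }i>r.\end{cases}
\]
For $J\subseteq\{1,\dots,n\}$ let $\omega_J$ be the wedge product of the $\omega_i$ with $i\in J$. Inside the rational differential forms on $V$ define
\[
K_q=\bigoplus_{|J|=n-q}S\,h^{-a}\omega_J.
\]
We give $x_i$ and $dx_i$ degree $1$. With the exterior derivative, $K$ is a complex of graded $R$-modules.

Write $\Omega^j$ for the polynomial $j$-forms. Given a list $\A$ and an integer $b$, put
\begin{equation}\label{eq: N}
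N(b)=\sum_{j\geq0}I_{b-j}(\A)\,\Omega^j\wedge K.
\end{equation}
This is a subcomplex of $K$ by (\ref{eq: leibniz}).

We can describe $N(b)$ in the basis above. Split $J$ into $J_1=J\cap\{1,\dots,r\}$ and $J_2=J\setminus J_1$, and let $\A_J$ be the list obtained by appending to $\A$ the forms $x_i$ with $i\in J_1$. Since $dx_i=x_i\omega_i$ for $i\leq r$, the module $N(b)$ is the direct sum of its components in the $S\,h^{-a}\omega_J$. The ideal of coefficients of $h^{-a}\omega_J$ is
\begin{equation}\label{eq: components}
\sum_{U\subseteq J_1}\Big(\prod_{i\in U}x_i\Big)I_{b-|J_2|-|U|}(\A)
=I_{b-|J_2|}(\A_J).
\end{equation}
The degree of $h^{-a}\omega_J$ is $|J_2|-ar$. Hence the pair $N(b)\subseteq K$ has the form required in Theorem~\ref{thm: criterion}, with $e=b-ar$.

\begin{prop}\label{prop: log}
Let $s,\sigma\geq0$ be integers and put $b=a(n-s)-\sigma$. Suppose that
\begin{equation}\label{eq: hyp log}
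w(X)+\sigma\geq(2a-1)\dim X-a
\end{equation}
for every nonzero subspace $X\subseteq V$. Then $H_q(K/N(b))=0$ for all $q\leq s$.
\end{prop}

\begin{proof}
We use induction on $n$, allowing all $r$, $s$, $\sigma$ and $\A$. If $n=0$, then $b\leq0$ and $N(b)=K$. For $n>0$ we check the two conditions of Theorem~\ref{thm: criterion}.

The complex $K$ is a tensor product over $k$ of complexes in one variable. For $i\leq r$ the differential of the $i$-th factor sends $x_i^j$ to $jx_i^j\omega_i$, where $j\geq-a>-p$. Its homology lies in nonnegative degrees. For $i>r$ the kernel is $k[x_i^p]$, and the cokernel is $k[x_i^p]\,x_i^{p-1}dx_i$, which lies in degrees at least $p$. A set $J$ of size $n-q$ has at least $n-r-q$ elements greater than $r$. By the K\"unneth formula, for $q\leq s$ the module $H_q(K)$ lies in degrees at least
\[
p\max\{0,n-r-q\}\geq a(n-r-s)\geq b-ar.
\]
This is condition (a).

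For (b), let $\B$ consist of $\A$ and $x_1,\dots,x_r$. Fix $z\neq0$, and put $X=X(\B,z)$ and $u=\dim X\geq1$. Renumber $x_1,\dots,x_r$ so that those vanishing at $z$ are $x_1,\dots,x_{r'}$. Extend these to coordinates on $V/X$, and extend further by $t_1,\dots,t_u$ to coordinates on $V$. Let $K'$, $N'(\,\cdot\,)$ and $\Omega'$ be the objects defined above for the space $V/X$, the integer $r'$ and the list $\A_X$.

The forms $x_{r'+1},\dots,x_r$ are units at $z$. Therefore the $S_z$-module spanned by the $\omega_i$ is generated by $\Omega^1$ and the $dx_i/x_i$ with $i\leq r'$. It follows that
\[
K_z=\bigoplus_{T\subseteq\{1,\dots,u\}}(K'\otimes_kk[t])_z\wedge dt_T .
\]
The submodule $(\Omega^j\wedge K)_z$ is generated by the modules $(\Omega')^i\wedge K'\wedge dt_T$ with $i+|T|\geq j$. For fixed $i$ and $T$, the largest ideal in (\ref{eq: N}) occurs at $j=i+|T|$. Using (\ref{eq: local}), we obtain
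\[
N(b)_z=\bigoplus_T\big(N'(b-w(X)-|T|)\otimes_kk[t]\big)_z\wedge dt_T .
\]

Filter $(K/N(b))_z$ by $|T|$. Differentiation in the variables $t_i$ increases $|T|$, so only the differential of $K'$ survives in the associated graded complex. Put $l=u-|T|$. The summand of this complex indexed by $T$ is
\[
\big((K'/N'(b'))\otimes_kk[t]\big)_z,\qquad b'=b-w(X)-u+l,
\]
with its homological index raised by $l$. Tensoring with $k[t]$ and localizing are exact. To prove (b) it is therefore enough to show that
\begin{equation}\label{eq: goal log}
H_q(K'/N'(b'))=0\qquad\text{for }q\leq s':=s+u-1-l.
\end{equation}

There is nothing to prove if $s'<0$. Otherwise define $\sigma'$ by $b'=a(n-u-s')-\sigma'$. Then
\[
\sigma'=w(X)+\sigma-(2a-1)u+a+(a-1)l,
\]
which is nonnegative by (\ref{eq: hyp log}). Let $Y$ be a subspace that properly contains $X$. Exactly $w(Y)-w(X)$ members of $\A_X$ do not vanish on $Y/X$, and (\ref{eq: hyp log}) for $Y$ gives
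\begin{align*}
w(Y)-w(X)+\sigma'&\geq w(Y)+\sigma-(2a-1)u+a\\
&\geq(2a-1)\dim(Y/X).
\end{align*}
The induction hypothesis now applies to $V/X$ and yields (\ref{eq: goal log}).
\end{proof}

We can now prove our first main result.

\begin{thm}\label{thm: any field}
Let $k$ be any field in which $m!\neq0$, and let $A_1,\dots,A_{2m+1}$ be invertible $n\times n$ matrices over $k$. Then
\[
(A_1\,|\cdots|\,A_{2m+1})^{(m)}
\]
has full permanent rank.
\end{thm}

\begin{proof}
First suppose that $k$ has characteristic $p>m+1$. We may assume that $k$ is algebraically closed. Let $\A$ be the list of column forms, and take $a=m+1$, $r=n$ and $s=\sigma=0$. Since $w(X)\geq(2a-1)\dim X$, Proposition~\ref{prop: log} gives
\[
K_0=N(an)_0+dK_1 .
\]
Put $\omega=\omega_1\wedge\dots\wedge\omega_n\in K_0$. For a Laurent polynomial $g$, define the residue of $g\omega$ to be the constant term of $g$. Every element of $dK_1$ has residue zero, because a Laurent polynomial of the form $x_i\,\partial g/\partial x_i$ has no constant term. The residue of $\omega$ is $1$. Thus some element of $N(an)_0$ has nonzero residue.

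By (\ref{eq: components}), the monomial $(x_1\cdots x_n)^a$ then appears in an element of $I_{an}(\A_{\{1,\dots,n\}})$. This ideal is generated in degree $an$, so the monomial appears in one of its generators $f_T\prod_{i\in U}x_i$. Hence $f_T$ contains a monomial all of whose exponents are $m$ or $m+1$, and Lemma~\ref{lem: perm} applies.

Next suppose that $k$ has characteristic zero. Consider the subring generated by the entries of the $A_i$, the inverses of their determinants, and $1/(m+1)!$. Its quotient by a maximal ideal is a finite field of characteristic greater than $m+1$, over which the $A_i$ remain invertible. Some maximal permanent is nonzero in that field, and hence in $k$.

It remains to treat the characteristic $p=m+1$. If $p=2$, the permanent of $A_1$ is its determinant. If $p$ is odd, the assertion follows from Theorem~\ref{thm: char p}, whose proof does not use this section.
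\end{proof}

The case $m=1$ reads as follows.

\begin{cor}\label{cor: three}
If $A$, $B$ and $C$ are invertible $n\times n$ matrices over any field, then $(A\,|\,B\,|\,C)$ has an $n\times n$ submatrix with nonzero permanent.
\end{cor}

\subsection{Nowhere-zero points}
The Alon-Jaeger-Tarsi conjecture asserts that for an invertible matrix $A$ over a finite field with at least four elements there is a vector $x$ such that neither $x$ nor $Ax$ has a zero coordinate. Alon and Tarsi \cite{at} proved it for fields whose order is not prime. Nagy and Pach \cite{np} proved it over $\F_p$ for $p>61$, $p\neq79$. DeVos proposed the following strengthening.

\begin{conj}[DeVos, see \cite{devos} and {\cite[\S1.3]{npt}}]
Let $A$ be an invertible $n\times n$ matrix over $\F_p$. For all subsets $X_i,Y_i\subseteq\F_p$ with $|X_i|=m+2$ and $|Y_i|=m$ there is an $x\in X_1\times\dots\times X_n$ with $(Ax)_i\notin Y_i$ for all $i$.
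\end{conj}

We obtain this with $2m+2$ in place of $m+2$. The link is Alon's Combinatorial Nullstellensatz \cite{alon}: if a monomial $x^\alpha$ of degree $\deg g$ appears in a polynomial $g$, and $|X_i|>\alpha_i$ for all $i$, then $g$ does not vanish identically on $\prod_iX_i$.

\begin{cor}\label{cor: choose}
Let $A$ be an invertible $n\times n$ matrix over a field $k$ in which $m!\neq0$. For all subsets $X_i,Y_i\subseteq k$ with $|X_i|=2m+2$ and $|Y_i|=m$ there is an $x\in X_1\times\dots\times X_n$ with $(Ax)_i\notin Y_i$ for all $i$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm: any field} to $2m+1$ copies of $A$. We get a nonzero permanent in which the $j$-th column of $A^{(m)}$ is used $\alpha_j\leq2m+1$ times. This permanent is $\prod_j\alpha_j!$ times the coefficient of $x^\alpha$ in $\prod_i(Ax)_i^m$, so that coefficient is nonzero. Now apply the Combinatorial Nullstellensatz to $\prod_i\prod_{y\in Y_i}((Ax)_i-y)$.
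\end{proof}

\begin{example}
Let $p\geq5$ and $m=1$. For every invertible matrix $A$ over $\F_p$ we find a vector $x\in\{\pm1,\pm2\}^n$ such that $Ax$ has no zero coordinate. This implies the Alon-Jaeger-Tarsi conjecture over $\F_p$.
\end{example}

\section{Permanents with many repeated rows}\label{sec:5}

Jaeger, Linial, Payan and Tarsi \cite{jlpt} conjectured that every vector of $\F_p^n$ is a subset sum of the union of any $c$ linear bases, for some $c$ that depends only on $p$. This led Alon, Linial and Meshulam to a stronger statement about permanents.

\begin{conj}[\cite{alm}, see also {\cite[Conjecture 2]{yu3}}]\label{conj: alm}
If $A_1,\dots,A_p$ are invertible $n\times n$ matrices over a field of odd characteristic $p$, then $(A_1\,|\cdots|\,A_p)^{(p-1)}$ has full permanent rank.
\end{conj}

The factor $2$ in Theorem~\ref{thm: any field} comes from the homology of the de Rham complex in low degrees. When $m$ is close to $p$ we do better with a complex that has no higher homology. We construct it in \S\ref{5.1} and derive the bound in \S\ref{5.2}.

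\subsection{A resolution by differential operators}\label{5.1}
Let $k$ be algebraically closed of characteristic $p$. Each $v\in V$ acts on $S$ as a directional derivative whose $p$-th power is zero. This makes $S$ a module over
\[
D=\Sym(V)/(v^p: v\in V)=k[\partial_1,\dots,\partial_n]/(\partial_1^p,\dots,\partial_n^p),
\]
and the action is $R$-linear. The $D$-module $S$ is free, with basis the monomials all of whose exponents are congruent to $-1$ modulo $p$.

Give each $\partial_i$ \emph{order} $1$, and let $F$ be the minimal free resolution of $k$ over $D$, graded by order. For $n=1$ it is
\[
\cdots\longrightarrow D\xrightarrow{\ \partial\ }D\xrightarrow{\ \partial^{p-1}\ }D\xrightarrow{\ \partial\ }D,
\]
and the generator of $F_q$ has order $\delta(q)$, where
\[
\delta(2j)=pj,\qquad\delta(2j+1)=pj+1.
\]
For general $n$, the resolution $F$ is the tensor product of $n$ such complexes; it is a special case of Tate's resolution \cite{tate}. One checks directly that
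\begin{equation}\label{eq: delta}
\delta(q)+\delta(q')\leq\delta(q+q'),\qquad 0\leq\delta(q)\leq pq/2
\end{equation}
for $q,q'\geq0$. So $F_q$ has a finite homogeneous basis whose elements $\tau$ have order $|\tau|\leq\delta(q)$.

In this section we put $K=S\otimes_DF$. We have $K_q=\bigoplus_\tau S\tau$, and setting $\deg\tau=-|\tau|$ makes $K$ a complex of graded $R$-modules. Since $S$ is free over $D$,
\begin{equation}\label{eq: homology}
H_q(K)=0\quad\text{for }q\neq0,\qquad H_0(K)\cong R\cdot(x_1\cdots x_n)^{p-1}.
\end{equation}

Given a list $\A$ and an integer $b$, let $N(b)$ be the span of all $g\otimes\xi$ where $\xi\in F$ is homogeneous and $g\in I_{b+|\xi|}(\A)$. This is a subcomplex, because the differential of $F$ preserves order. By (\ref{eq: leibniz}), for any homogeneous basis of $F_q$ we have
\[
N(b)_q=\bigoplus_\tau I_{b+|\tau|}(\A)\,\tau.
\]
Thus $N(b)\subseteq K$ has the form required in Theorem~\ref{thm: criterion}, with $e=b$. Minimal resolutions are unique up to graded isomorphism, so this pair of complexes of $R$-modules may be computed in any linear coordinates on $V$.

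\subsection{The bound in characteristic $p$}\label{5.2}
The induction follows the same plan as in \S\ref{sec:4}.

\begin{prop}\label{prop: tate}
Let $s,\sigma\geq0$ be integers and put $b=(p-1)n-\sigma$. Suppose that
\begin{equation}\label{eq: hyp tate}
w(X)+\sigma\geq(p-1)\dim X+\delta(s+\dim X-1)
\end{equation}
for every nonzero subspace $X\subseteq V$. Then $H_q(K/N(b))=0$ for all $q\leq s$.
\end{prop}

\begin{proof}
We use induction on $n$. If $n=0$, then $b\leq0$ and $N(b)=K=k$. Let $n>0$. Condition (a) of Theorem~\ref{thm: criterion} follows from (\ref{eq: homology}), since $b\leq(p-1)n$.

We verify (b) with $\B=\A$. Fix $z\neq0$, and put $X=X(\A,z)$ and $u=\dim X\geq1$. Choose a complement of $X$ in $V$, and let $t_1,\dots,t_u$ be a basis of the linear forms that vanish on the complement. Then $K=K''\otimes_kK'$, where $K''$ and $K'$ are the complexes of \S\ref{5.1} for $X$ and $V/X$. Let $N'(\,\cdot\,)\subseteq K'$ be the subcomplexes defined by $\A_X$. Write $K''=\bigoplus_\tau k[t]\tau$. By (\ref{eq: local}),
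\[
N(b)_z=\bigoplus_\tau\big(k[t]\tau\otimes_kN'(b-w(X)+|\tau|)\big)_z .
\]

Filter $(K/N(b))_z$ by the homological index in $K''$. The filtration is finite on each term. A basis element $\tau$ of $K''_l$ contributes to the associated graded complex the summand
\[
\big(k[t]\otimes_k(K'/N'(b'))\big)_z,\qquad b'=b-w(X)+|\tau|,
\]
with its homological index raised by $l$. It is therefore enough to show that
\begin{equation}\label{eq: goal tate}
H_q(K'/N'(b'))=0\qquad\text{for }q\leq s':=s+u-1-l.
\end{equation}

We may assume that $s'\geq0$. Define $\sigma'$ by $b'=(p-1)(n-u)-\sigma'$. Since $|\tau|\leq\delta(l)$, the inequalities (\ref{eq: hyp tate}) and (\ref{eq: delta}) give
\[
\sigma'=w(X)+\sigma-(p-1)u-|\tau|\geq\delta(s+u-1)-\delta(l)\geq0.
\]
If $Y$ properly contains $X$ and $u'=\dim(Y/X)$, then in the same way
\begin{align*}
w(Y)-w(X)+\sigma'&\geq w(Y)+\sigma-(p-1)u-\delta(l)\\
&\geq(p-1)u'+\delta(s+u+u'-1)-\delta(l)\\
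&\geq(p-1)u'+\delta(s'+u'-1).
\end{align*}
So the induction hypothesis applies to $V/X$ and gives (\ref{eq: goal tate}).
\end{proof}

\begin{thm}\label{thm: char p}
Let $k$ be a field of odd characteristic $p$, let $1\leq m\leq p-1$, and put $c=m+(p+1)/2$. If $A_1,\dots,A_c$ are invertible $n\times n$ matrices over $k$, then $(A_1\,|\cdots|\,A_c)^{(m)}$ has full permanent rank. In particular, Conjecture~\ref{conj: alm} holds with $(3p-1)/2$ matrices in place of $p$.
\end{thm}

\begin{proof}
We may assume that $k$ is algebraically closed. Let $\A$ consist of the column forms of the $A_i$, together with $p-1-m$ copies of the basis $x_1,\dots,x_n$. This list is made up of $(3p-1)/2$ bases. For a subspace $X$ of dimension $u\geq1$, the bound (\ref{eq: delta}) gives
\[
w(X)\geq\frac{3p-1}{2}\,u\geq(p-1)u+\delta(u-1).
\]
Proposition~\ref{prop: tate} with $s=\sigma=0$ now says that
\[
S=I_{(p-1)n}(\A)+\sum_{i=1}^n\partial_iS .
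\]
The monomial $(x_1\cdots x_n)^{p-1}$ appears in no element of $\partial_iS$. It must therefore appear in a product of $(p-1)n$ members of $\A$. Remove from this product the factors that come from the appended bases. What remains is a product of column forms containing a monomial $x^\beta$ with $m\leq\beta_i\leq p-1$ for all $i$. Lemma~\ref{lem: perm} completes the proof.
\end{proof}

For $p=3$ and $m=2$ this recovers the theorem of Yu \cite{yu3}. The standard passage from permanents to subset sums \cite{alm,alon} gives the following.

\begin{cor}
Let $p$ be an odd prime. Every vector of $\F_p^n$ is a subset sum of the union, with repetitions, of any $(3p-1)/2$ linear bases.
\end{cor}

\begin{proof}
Let $M$ be the matrix whose columns are the given vectors, and let $y\in\F_p^n$. Consider
\[
g(\epsilon)=\prod_{i=1}^n\Big(1-\big((M\epsilon)_i-y_i\big)^{p-1}\Big).
\]
The coefficients of the squarefree monomials of degree $(p-1)n$ in $g$ are, up to sign, the maximal permanents of $M^{(p-1)}$. One of these is nonzero by Theorem~\ref{thm: char p}. The Combinatorial Nullstellensatz provides a vector $\epsilon$ with entries in $\{0,1\}$ and $g(\epsilon)\neq0$, which means that $M\epsilon=y$.
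\end{proof}

In both of our bounds, the excess over the conjectured constant comes from the range of indices in condition (b) of Theorem~\ref{thm: criterion}. That range is needed because Lemma~\ref{lem: chase} uses nothing about the homology modules except their dimension. We do not know whether finer information about their local cohomology would lead to Conjectures~\ref{conj: kahn} and~\ref{conj: alm}.

\begin{thebibliography}{99}

\bibitem{alon} N. Alon, \emph{Combinatorial Nullstellensatz}, Combin. Probab. Comput. \textbf{8} (1999), 7--29.

\bibitem{alm} N. Alon, N. Linial and R. Meshulam, \emph{Additive bases of vector spaces over prime fields}, J. Combin. Theory Ser. A \textbf{57} (1991), 203--210.

\bibitem{at} N. Alon and M. Tarsi, \emph{A nowhere-zero point in linear mappings}, Combinatorica \textbf{9} (1989), 393--395.

\bibitem{bath} D. Bath, \emph{Hyperplane arrangements satisfy (un)twisted logarithmic comparison theorems, applications to $\mathcal{D}_X$-modules}, Forum Math. Pi \textbf{12} (2024).

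\bibitem{btx} R. Burity, \c{S}. O. Toh\u{a}neanu and Y. Xie, \emph{Homological properties of ideals generated by fold products of linear forms}, Michigan Math. J. \textbf{74} (2024).

\bibitem{ch} A. Conca and J. Herzog, \emph{Castelnuovo-Mumford regularity of products of ideals}, Collect. Math. \textbf{54} (2003), 137--152.

\bibitem{ds} H. Derksen and J. Sidman, \emph{Castelnuovo-Mumford regularity by approximation}, Adv. Math. \textbf{188} (2004), 104--123; arXiv:math/0211279.

\bibitem{devos} M. DeVos, \emph{Matrix choosability}, J. Combin. Theory Ser. A \textbf{90} (2000), 197--209.

\bibitem{eisenbud} D. Eisenbud, \emph{The geometry of syzygies}, Graduate Texts in Mathematics 229, Springer, 2005.

\bibitem{esv} H. Esnault, V. Schechtman and E. Viehweg, \emph{Cohomology of local systems on the complement of hyperplanes}, Invent. Math. \textbf{109} (1992), 557--561.

\bibitem{glp} L. Gruson, R. Lazarsfeld and C. Peskine, \emph{On a theorem of Castelnuovo, and the equations defining space curves}, Invent. Math. \textbf{72} (1983), 491--506.

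\bibitem{jlpt} F. Jaeger, N. Linial, C. Payan and M. Tarsi, \emph{Group connectivity of graphs---a nonhomogeneous analogue of nowhere-zero flow properties}, J. Combin. Theory Ser. B \textbf{56} (1992), 165--182.

\bibitem{np} J. Nagy and P. P. Pach, \emph{The Alon--Jaeger--Tarsi conjecture via group ring identities}, J. Eur. Math. Soc. (2025), doi:10.4171/JEMS/1640.

\bibitem{npt} J. Nagy, P. P. Pach and I. Tomon, \emph{Additive bases, coset covers, and non-vanishing linear maps}, arXiv:2111.13658.

\bibitem{tate} J. Tate, \emph{Homology of Noetherian rings and local rings}, Illinois J. Math. \textbf{1} (1957), 14--27.

\bibitem{yu1} Y. Yu, \emph{The permanent rank of a matrix}, J. Combin. Theory Ser. A \textbf{85} (1999), 237--242.

\bibitem{yu3} Y. Yu, \emph{The permanent rank of a matrix (part three): note on the additive basis conjecture}, arXiv:2510.01300.

\end{thebibliography}

\end{document}
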